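\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}

\title{Pooling Meets Symmetrization:\\ Breaking the $n^{d/2}$ Barrier for Klee's Measure Problem in Dimensions $d\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Since the work of Overmars and Yap (SICOMP'91), the best exponent known for computing the volume of a union of $n$ axis-parallel boxes in $\RR^d$, $d\ge3$, has been $d/2$. K\"unnemann (FOCS'22) and Gorbachev and K\"unnemann (SoCG'23) derived matching or nearly matching lower bounds in small dimensions from the 3-uniform hyperclique hypothesis. That hypothesis was recently refuted. Does the barrier fall with it?

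We show that it does, in every dimension $d\ge 3$. There is an absolute constant $c<1/2$ such that Klee's measure problem in $\RR^d$ can be solved deterministically in time $O(n^{cd})$. The constant we obtain is very close to $1/2$.

The algorithm rests on (1) a pooling lemma, which writes each of many entrywise products of vectors as a short combination of vectors from a small common pool, and (2) symmetrization over a linear code, which either compresses a factor of a large sum or lets us permute its variables.
\end{abstract}

\section{Introduction}

Klee's measure problem~\cite{Klee77} asks for the volume of the union of $n$ axis-parallel boxes in $\RR^d$. In the plane, a sweep solves it in $O(n\log n)$ time. For $d\ge3$, Overmars and Yap~\cite{OY91} achieved $O(n^{d/2}\log n)$, and Chan~\cite{Chan10,Chan13} improved this to $O(n^{d/2})$. For general boxes, no polynomial improvement has been found in 35 years; see~\cite{Emmerich26} for a recent account.

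A series of conditional lower bounds suggested that none exists. Chan~\cite{Chan10} showed that $d/2$ is optimal for combinatorial algorithms, under the combinatorial $k$-clique hypothesis. For unrestricted algorithms, K\"unnemann~\cite{Kunnemann22} derived the tight exponent $3/2$ for $d=3$ from the 3-uniform hyperclique hypothesis. Under the same hypothesis, Gorbachev and K\"unnemann~\cite{GK23} obtained the exponents $40/21$ for $d=4$, $20/9$ for $d=5$, and $d/3+\Theta(\sqrt d)$ in general. They asked whether the known algorithms can be shown to be optimal for $d\ge4$.

In November 2026, three papers refuted the hyperclique hypothesis~\cite{Fischer26,ALPPW26,CIMY26}. This removes the lower bounds for unrestricted algorithms. It does not improve the upper bound, because the reductions lead from hypercliques to boxes. Moreover, a hyperclique instance consists of constantly many tables, whereas boxes interact on about $\log n$ different scales. We are left with the following question:
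\begin{center}
\emph{Is the exponent $d/2$ optimal for Klee's measure problem in any dimension $d\ge3$?}
\end{center}

\subsection{Our Results}

The answer is no. We prove this for a weighted version of the problem. Given boxes $B_1,\dots,B_n$ inside a box $B_0$ and real weights $z_1,\dots,z_n$, the \emph{box integral} is
\[
\int_{B_0}\ \prod_{i\ge1:\ x\in B_i} z_i\ \,dx .
\]
If all weights are $0$, this is the volume left uncovered. As usual for this problem, we work on the real RAM and treat $d$ as a constant.

\begin{theorem}\label{thm:main}
There is an absolute constant $c<1/2$ such that, for every $d\ge3$, the box integral of $n$ boxes in $\RR^d$ can be computed deterministically in time $O(n^{cd})$.
\end{theorem}

The theorem is unconditional, and the saving in the exponent grows linearly with $d$. The only algebraic algorithms we use are two classical bounds for rectangular matrix multiplication. In particular, the proof does not depend on the recent refutations.

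We isolate the algebraic core of the problem in the following definition. Let $N=2^{\nu_0}\le r$ be powers of two. We view a tuple $a=(a_1,\dots,a_k)\in\{0,\dots,r-1\}^k$ as a string of bits, and write $(l,i)$ for the position of the $i$-th least significant bit of $a_l$.

\begin{definition}\label{def:thin}
Let $k\ge3$. Functions $F_1,\dots,F_k\colon\{0,\dots,r-1\}^k\to\RR$ are \emph{$(\alpha,\eta)$-thin} if, for every $j$ and every \emph{scale} $\nu\le\nu_0$, we can write
\[
F_j(a)=\sum_{y\le 2^\nu N^\eta} f(a,y)\sum_{p\le N^\alpha}u_1(a,y,p)\,u_2(a,y,p)\,u_3(a,y,p)
\]
with the following properties.
\begin{itemize}
\item \textbf{Table condition:} $f$ does not depend on the bits in $S_j^\nu=\{(l,i)\mid l\ne j,\ i\le\nu\}$, and its table can be computed in time $O(r^kN^\eta 2^{-\nu})$.
\item \textbf{Weight condition:} $u_l$ does not depend on $a_l$, and each of its values can be computed in polylogarithmic time.
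\end{itemize}
\end{definition}

For example, if $k=3$ and $\eta$ is negligible, then $F_1$ has a $2^\nu$-term description on every aligned $2^\nu\times2^\nu$ block of pairs $(a_2,a_3)$. Our main technical result says that such functions can be multiplied and summed without visiting every point.

\begin{theorem}\label{thm:thin}
For all $k\ge3$ and $\alpha>0$ there are $\eta>0$ and $D$ such that the following holds. If $r\ge N^D$ and $F_1,\dots,F_k$ are $(\alpha,\eta)$-thin, then $\sum_a F_1(a)\cdots F_k(a)$ can be computed in time $\tO(r^kN^{-\eta})$.
\end{theorem}

We sketch how this applies to boxes. The full proof is in Appendices~\ref{app:reductions} and~\ref{app:large}.

\begin{proof}[Proof sketch for Theorem~\ref{thm:main}]
A standard partition reduces the problem to instances in which each of $m$ boxes restricts only two coordinates. Cut every axis into $r\approx\sqrt m$ slabs. Inside a typical grid cell $a$, the boxes are essentially slabs, so the integral over the cell is a product $F_1(a)\cdots F_d(a)$ of one-dimensional integrals. Visiting all cells takes $m^{d/2}$ steps.

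Now let the coordinates other than $a_j$ range over $2^\nu$ consecutive slabs each. The integrand of $F_j$ then changes at only about $2^\nu$ breakpoints, and each change is caused by one pair of axes. This makes the functions thin. Cells with unusually many box corners are rare, and we treat them combinatorially. For large $d$, we combine the axes into three groups and use Theorem~\ref{thm:thin} with $k=3$.
\end{proof}

The proof of Theorem~\ref{thm:thin} has two parts. \emph{Pooling} (Section~\ref{sec:pooling}) replaces weights that vary from block to block by weights shared among many blocks, so that matrix multiplication applies. This suffices if all $F_j$ have their short descriptions along the same bits, but the sets $S_j^\nu$ differ. \emph{Symmetrization} (Section~\ref{sec:symm}) brings them together. It writes $F_j$ as a function with a smaller table, minus a few copies of $F_j$ whose bits have moved towards a common position. A function with a smaller table can be treated as one more weight on a finer scale, so we make progress in both cases.

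\subsection{Consequences: Improved upper bounds}

\begin{corollary}\label{cor:consequences}
There is a constant $c<1/2$ such that the following problems can be solved in time $O(n^{cd})$ for every $d\ge3$:
\begin{enumerate}
\item Klee's measure problem, and deciding whether $n$ boxes cover a given box. For integer coordinates of $O(\log n)$ bits, this also holds on the word RAM.
\item The depth problem (finding the largest number of boxes with a common point), on the unit-cost real RAM.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first item, set all weights to $0$. The algorithm then uses only ring operations and finitely many rational constants, and its branching does not depend on computed volumes. On the word RAM, we run it modulo $O(\log n)$ small primes and apply Chinese remaindering.

For the second item, replace coordinates by their ranks, with left endpoints first in case of ties. Give each box the weight $z=(2n)^d+1$. If the depth is $\Delta$, the box integral lies in $[z^\Delta,z^{\Delta+1})$.
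\end{proof}

The second item uses numbers of up to $\Theta(n\log n)$ bits, in the manner of Yuval~\cite{Yuval76}. We do \emph{not} obtain a faster word RAM algorithm for the depth problem.

\paragraph{Related Work.}
Faster algorithms are known for special boxes, such as cubes and orthants~\cite{Bringmann12,Chan13}. Our geometric preprocessing uses the partition of Overmars and Yap~\cite{OY91} and Chan's elimination of slabs~\cite{Chan13}.

The pooling lemma is closest to the algorithm of Alman and Vassilevska Williams~\cite{AV26} for selected entries of a thin matrix product, which also shares intermediate products among many outputs. Our version reconstructs whole vectors. Its proof combines aggregation in the style of Pan~\cite{Pan78} with Nisan--Wigderson designs~\cite{NW94}. Fast thin $k$-wise matrix products follow from it, but we do not claim these as new; see~\cite{Rect26}.

Exchanging two indices, so that one part of a sum has fewer terms and the other has a new dependency pattern, is the starting point of the hyperclique algorithm of Alman, Li, Pant, Pratt and Williams~\cite{ALPPW26}. They amplify the gain through tensor powers and a degree threshold. We instead sum over a linear code of exchanges, and we repeat the step on several scales.

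\section{Pooling}\label{sec:pooling}

In Sections~\ref{sec:pooling} and~\ref{sec:symm}, running times ignore factors polylogarithmic in the size of the index set. Size parameters are assumed to exceed a sufficiently large constant. We use two standard facts.

\begin{fact}\label{fact:mm}
\emph{(a)} An $n\times n^{0.17}$ matrix and an $n^{0.17}\times n$ matrix can be multiplied in time $\tO(n^2)$~\cite{Coppersmith82}.
\emph{(b)} For every $\theta>0$ there is $C$ such that an $n\times n$ matrix and an $n\times n^C$ matrix can be multiplied in time $O(n^{C+1+\theta})$~\cite{LottiRomani83}.
\end{fact}

We use (b) in the following form, obtained by cutting a matrix into squares. If $s,s'\le R$, then one $s\times s'$ matrix can be applied to $B\ge R^C$ vectors in time $O((s+s')R^\theta)$ per vector.

\begin{fact}\label{fact:codes}
The following objects exist and can be found greedily in time $2^{O(m)}$.
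\emph{(a)} A linear code in $\mathbb F_2^m$ of any dimension at most $m/8$ and with minimum distance at least $m/4$.
\emph{(b)} For constants $\zeta,C>0$, a family of $2^{Cm}$ sets of size $2m$, in a universe of size $O(m)$, whose pairwise intersections have size at most $\zeta m$.
\end{fact}

Both are Gilbert--Varshamov bounds. For (b), take the graphs of words of length $2m$ over an alphabet of constant size $Q$. Each word excludes at most $4^mQ^{2m-\zeta m}$ words.

\begin{definition}
A function on $E_1\times\dots\times E_k$ is \emph{$K$-compressed in direction $l$} if it depends on $e_l$ only through a given map that takes at most $|E_l|/K$ values. Such a function is stored as a table of correspondingly smaller size. For functions of bit strings, a direction is a set of bit positions.
\end{definition}

In particular, a function that does not depend on $e_l$ is $|E_l|$-compressed in direction $l$. We write $\odot$ for the entrywise product.

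\begin{lemma}[Pooling Lemma]\label{lem:pool}
For all $k\ge1$ and $\theta,C>0$ there is $D$ such that the following holds. Let $E=E_1\times\dots\times E_k$, and let $u_l\colon E\to\RR^R$ be $R^D$-compressed in direction $l$, for $l=1,\dots,k$. In time $O(|E|R^\theta)$ we can compute a \emph{pool} of $O(|E|/R^C)$ vectors $J_1,J_2,\ldots\in\RR^R$, together with representations
\[
u_1(e)\odot\dots\odot u_k(e)=\sum_{s=1}^{O(R^\theta)}c_s(e)\,J_{\pi_s(e)}\qquad(e\in E)
\]
with scalars $c_s(e)$. The maps $\pi_s$ depend on the sizes and the compression maps, but not on the values of the $u_l$.
\end{lemma}

\begin{proof}
We first treat the special case of products $U_a\odot V_b$ for $(a,b)\in A\times B$, where $|A|,|B|\ge R^D$. Let $h=\lceil4/\theta\rceil$. After padding, $R=2^{hm}$, and a coordinate $\xi$ consists of $h$ blocks of $m$ bits. For an assignment $v$ to some blocks, let $\one_v$ be the indicator vector of the coordinates that agree with $v$. The procedure is recursive. It maintains sets $\mathcal U$ and $\mathcal V$ of blocks such that $U_a(\xi)$ depends only on the blocks in $\mathcal U$, and $V_b(\xi)$ only on those in $\mathcal V$. Initially both sets contain all blocks.

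\emph{Base case.} If $|\mathcal U|\le2$, then $U_a\odot V_b=\sum_vU_a(v)\,(\one_v\odot V_b)$, where $v$ ranges over at most $4^m$ assignments. We put the at most $4^m|B|$ vectors $\one_v\odot V_b$ into the pool. The case $|\mathcal V|\le2$ is symmetric.

\emph{Recursive step.} Let $\xi_1$ consist of the first two blocks of $\mathcal U$. Let $\xi_2$ be a block of $\mathcal V$ different from these, and let $\xi'$ be the remaining bits. Put $K=\lceil2^{7m}R^{C+1}\rceil$. Take sets $S_1,\dots,S_K\subseteq\{1,\dots,L\}$ from Fact~\ref{fact:codes}(b), with $\zeta$ to be fixed below, and choose $S'_s\subset S_s$ of size $m$. After padding $A$ and $B$, we write
\[
a=(a',s,y_{\overline{S'_s}}),\qquad b=(b',x_{\overline{S_s}}),\qquad \xi_1=x_{S_s},\qquad \xi_2=y_{S'_s},
\]
where $x,y\in\{0,1\}^L$. Thus $b$ supplies $L-2m$ bits of $x$, whose positions are determined by $s$.

For fixed $a'$ and $b'$, this turns $U_a(\xi)$ and $V_b(\xi)$ into functions $U^s(x,y,\xi')$ and $V^s(x,y,\xi')$, one pair for each $s$. The function $U^s$ depends on $x$ only through $x_{S_s}$, and $V^s$ depends on $y$ only through $y_{S'_s}$. With $\widehat U=\sum_sU^s$ and $\widehat V=\sum_sV^s$ we have
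\begin{equation}\label{eq:aggregate}
U^sV^s=\widehat U\widehat V-(\widehat U-U^s)\,\widehat V-U^s\,(\widehat V-V^s).
\end{equation}
Fix $\tau=(s,x_{\overline{S_s}},y_{\overline{S'_s}})$. Every term of~\eqref{eq:aggregate} is now a vector indexed by $\xi$, and the left side is $U_a\odot V_b$. We treat the three terms on the right in turn.
\begin{enumerate}
\item Split $\widehat U\widehat V$ into $8^m$ vectors according to the value $v$ of $(\xi_1,\xi_2)$. Each of them is determined by $(a',b',x,y,v)$ and does not otherwise depend on $s$. There are $64^m|A||B|/K$ such tuples, and we put the corresponding vectors into the pool.

\item For $s'\ne s$, the function $U^{s'}$ depends on at most $\zeta m$ bits of $\xi_1$. Hence $\widehat U-U^s=\sum_{|I|\le\zeta m}\xi_1^I\,U^I$, where $\xi_1^I$ is the product of the bits of $\xi_1$ indexed by $I$. The vector $U^I$ is determined by $a'$ and $\tau$, and it depends only on the blocks in $(\mathcal U\cup\{\xi_2\})\setminus\xi_1$. For each $\tau$ and $I$, we recurse on $U^I\odot\widehat V$, with $(a',b')$ in place of $(a,b)$ and with $\mathcal V$ reset to all blocks. We multiply the resulting pool vectors by $\xi_1^I$.

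\item Likewise, $\widehat V-V^s=\sum_{|I|\le\zeta m}\xi_2^I\,V^I$, where $V^I$ is determined by $b'$ and $\tau$ and depends only on the blocks in $(\mathcal V\cup\xi_1)\setminus\{\xi_2\}$. We recurse on $U^s\odot V^I$ in the same way, keeping $\mathcal U$.
\end{enumerate}

\emph{Analysis.} In the second term, $|\mathcal U|$ decreases. In the third, $\mathcal U$ and $\xi_1$ stay the same and $|\mathcal V\setminus\xi_1|$ decreases. So the depth is at most $(h+1)^2$. Choose $\zeta$ so small that $\binom{2m}{\le\zeta m}^{(h+1)^2}\le2^m$. Then the recursion tree of one pair $(a,b)$ has $O(2^m)$ nodes, and its representation has $O(16^m)=O(R^\theta)$ terms.

Each level divides $|A|$ and $|B|$ by $R^{O(1)}$. For large $D$, every node therefore contributes $O(64^m|A||B|/K)$ pool vectors, summed over all values of the indices $\tau$ on its path. The pool thus has size $O(|A||B|/R^{C+1})$. All auxiliary vectors depend on only one of $a'$ and $b'$, so computing them takes time $(|A|+|B|)R^{O(1)}$. No choice in the procedure depends on the data. This settles the special case.

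\emph{General $k$.} We use induction. For $k=1$, the table of $u_1$ is the pool. Let $k\ge2$, and let $D_2$ be the constant of the special case for the parameters $\theta/2$ and $C+\theta$. Write $e=(e',e_k)$. For each $e_k$, apply the induction hypothesis with parameters $\theta/2$ and $D_2$ to obtain
\[
u_1(e)\odot\dots\odot u_{k-1}(e)=\sum_sc_s(e)\,J_{\pi_s(e')}(e_k).
\]
The maps $\pi_s$ are the same for all $e_k$. Fix $s$ and put $M=\lceil R^{D_2}\rceil$. Split the values of $e'$ into groups $A$ of size at most $M$ on which $\pi_s$ is constant. Split the values of $e_k$ into groups $B$ of size at most $M$ on which the compression map of $u_k$ is constant. If $D\ge D_2$, padding all groups to size $M$ costs a constant factor. On $A\times B$, the vector $u_k(e)$ depends only on $e'$, and $J_{\pi_s(e')}(e_k)$ depends only on $e_k$. So the special case applies to each $A\times B$.
\end{proof}

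\section{Symmetrization}\label{sec:symm}

\begin{lemma}[Swap groups]\label{lem:swap}
Consider $m$ disjoint pairs of bit positions, and let $K\le2^{m/8}$ be a power of two. There is a group $\Gamma$ of $K$ bit permutations such that every $\gamma\ne\id$ swaps at least $m/4$ of the pairs and fixes all other positions. It has at most $2\cdot4^m/K$ orbits on the $4^m$ assignments to these bits.
\end{lemma}
\begin{proof}
Let the words of the code in Fact~\ref{fact:codes}(a) select the pairs to be swapped. By Burnside's lemma, the number of orbits is at most $(4^m+K4^m2^{-m/4})/K$.
\end{proof}

For a function $F$, let $\widehat F=\sum_{\gamma\in\Gamma}F\circ\gamma$. This function is constant on orbits, so it is $K/2$-compressed in the direction formed by the $m$ pairs. We apply the identity
\begin{equation}\label{eq:symm}
F=\widehat F-\sum_{\gamma\ne\id}F\circ\gamma
\end{equation}
twice. The first application evaluates a fixed form on many inputs.

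\begin{lemma}\label{lem:batch}
For every $k\ge3$ there is $C$ such that the following holds. Given a $k$-linear form $w$ on $(\RR^T)^k$ and $B\ge T^C$ inputs, the sum of the values of $w$ on these inputs can be computed in time $O(B\,T^{k-1-1/100})$.
\end{lemma}
\begin{proof}
Let $\theta=1/1000$. For $k\ge4$, form the tensor products of the first $\lceil k/2\rceil$ and of the last $\lfloor k/2\rfloor$ arguments, and view $w$ as a matrix. Fact~\ref{fact:mm}(b) gives time $O(T^{\lceil k/2\rceil+\theta})$ per input, and $\lceil k/2\rceil\le k-2$.

Let $k=3$. After padding, $T=2^{8m}$ with $8\mid m$. Denote the coefficients by $w(x,y,z)$, and split $y=(u,y')$ with $u\in\{0,1\}^m$. Divide the inputs into groups $(f_v,g_v,h_v)_{v\in\{0,1\}^m}$. One group contributes the inner product $\langle P,Q\rangle$, where
\[
P(u,v,y',z)=g_v(u,y')\,h_v(z),\qquad Q(u,v,y',z)=\sum_xw(x,u,y',z)\,f_v(x).
\]
Apply~\eqref{eq:symm} to $P$, using the pairs $(u_i,v_i)$ and $K=2^{m/8}=T^{1/64}$. We bound the time per group.

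Consider $\langle\widehat P,Q\rangle$. On one orbit, the values of $\widehat P$ form the product of a $T^{7/8}\times K$ matrix and a $K\times T$ matrix. By Fact~\ref{fact:mm}(a), all orbits together take time $\tO((4^m/K)\,T^2/2^m)=\tO(2^mT^2/K)$. It remains to sum $Q$ over each orbit. These $O(2^mT^2/K)$ sums are the image of $(f_v)_v$ under a matrix that is the same for all groups. By Fact~\ref{fact:mm}(b), they take time $O(2^mT^{2+\theta}/K)$.

Now let $\gamma\ne\id$ swap the pairs with indices in $A$. Then
\begin{align*}
\langle P\circ\gamma,Q\rangle&=\sum_{v_{\bar A}}\ \sum_{u_A,z}h_{(u_A,v_{\bar A})}(z)\sum_{x,u_{\bar A},y'}w(x,u,y',z)\,G(x,u,y'),\\
\text{where}\quad G(x,u,y')&=\sum_{v_A}f_v(x)\,g_{(u_A,v_{\bar A})}\bigl((v_A,u_{\bar A}),y'\bigr).
\end{align*}
For fixed $v_{\bar A}$, the array $G$ is the product of a $T\times2^{|A|}$ matrix and a $2^{|A|}\times T$ matrix, with $2^{|A|}\le T^{1/8}$. The innermost sum then applies a fixed matrix of size at most $T^2\times T^2$ to $G$. By Fact~\ref{fact:mm}, this $\gamma$ takes time $O(2^{m-|A|}T^{2+\theta})$. Since $|A|\ge m/4$, all $\gamma$ together take time $O(2^mT^{2+\theta}/K)$.

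The total is $O(T^{2-1/64+\theta})$ per input.
\end{proof}

Together with pooling, this handles functions whose short descriptions are aligned.

\begin{lemma}[Alignment Lemma]\label{lem:aligned}
For every $k\ge3$ there is $D_1\ge1$ such that the following holds. Let $X$ be the set of all bit strings of some length, and let $S$ be a set of positions with $2^{|S|}\le T^k$. For $j=1,\dots,k$, let
\[
G_j(a)=\sum_{y\le T}f_j(a,y)\,W_j(a,y),
\]
where $f_j$ does not depend on $a_S$ and $W_j$ is $T^{D_1}$-compressed. Suppose that the $k$ directions of compression are disjoint from each other and from $S$. Then $\sum_{a\in X}\prod_jG_j(a)$ can be computed in time $O(|X|\,2^{-|S|}\,T^{k-1-1/200})$.
\end{lemma}
\begin{proof}
Let $e$ denote the bits outside $S$. The sum equals $\sum_ew_e(f_1(e,\cdot),\dots,f_k(e,\cdot))$, where the form $w_e$ has coefficients $\sum_{a_S}\prod_jW_j(a,y_j)$.

Regard each $W_j$ as a vector of length $R=T^{2k}$, indexed by $(a_S,y_1,\dots,y_k)$ and padded with zeros. Apply Lemma~\ref{lem:pool} with $\theta=1/(400k)$ and the constant $C$ of Lemma~\ref{lem:batch}, once for each assignment to the bits outside $S$ and the $k$ directions. Sum every pool vector over $a_S$. This expresses each $w_e$ as a combination of $O(T^{1/200})$ forms from a pool of $O(|X|2^{-|S|}/R^C)$ forms.

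Absorb the scalars into $f_1$ and collect the inputs of each form. Padding every collection to size at least $T^C$ adds only $O(|X|2^{-|S|})$ inputs. Now apply Lemma~\ref{lem:batch}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thin}]
Call a bit $(l,i)$ \emph{local} if $i\le\nu_0$, and \emph{global} otherwise. We will choose $\eta$ small, then a constant $C$ large, and finally $D$ large.

We first simplify the weights. Fix pairwise disjoint sets $\mathcal D_1,\dots,\mathcal D_k$, each consisting of $\lfloor\log_2(r/N)/k\rfloor$ global bits from each of $a_1$, $a_2$ and $a_3$. Consider the representation of $F_j$ at scale $\nu$. Regard $u_1,u_2,u_3$ as vectors of length at most $N^{k+2+\alpha}$, indexed by the local bits, $y$ and $p$. The vector $u_l$ does not depend on the bits of $\mathcal D_j$ that belong to $a_l$. So for large $D$ we can apply Lemma~\ref{lem:pool} on $\mathcal D_j$, once for each assignment to the other global bits.

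Sum the pool vectors over $p$ and absorb the scalars into $f$. In time $O(r^kN^{2\eta}2^{-\nu})$, this writes $F_j$ as a sum of $O(N^\eta)$ \emph{simple} functions
\begin{equation}\label{eq:simple}
\sum_{y\le T}f(a,y)\,W(a,y),\qquad T=2^\nu N^\eta,
\end{equation}
where $f$ does not depend on $S_j^\nu$ and $W$ is $N^C$-compressed in direction $\mathcal D_j$.

We now set up an induction. A \emph{configuration} of order $\ell$ and width $\kappa\in(0,1]$ consists of functions $G_1,\dots,G_k$ and an integer $t$ with $\kappa\nu_0\le t\le\nu_0$. Call the bits $(l,i)$ with $t<i\le\nu_0$ \emph{used}. We require:
\begin{itemize}
\item For $\ell$ \emph{live} indices $j$, we have $G_j=F_j\circ\sigma_j$, where $\sigma_j$ permutes only used bits.
\item The other $G_j$ are given as tables. They are $N^\kappa$-compressed in pairwise disjoint directions that consist of used bits.
\end{itemize}
The input is a configuration of order $k$ and width $1$. So the theorem follows from the next claim, if we also take $\eta\le\eps(k,1)$.

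\begin{claim}
For all $\ell$ and $\kappa$ there is $\eps(\ell,\kappa)>0$ such that, for all sufficiently small $\eta$ and suitable $C$ and $D$, the sum $\sum_a\prod_jG_j(a)$ of any such configuration can be computed in time $O(r^kN^{-\eps(\ell,\kappa)})$.
\end{claim}

We use induction on $\ell$. Put $\nu=\lfloor\kappa\nu_0/(2D_1)\rfloor$ and $\theta=1/(1000k)$. For small $\eta$ we have $T\le4^\nu$, and hence $T^{D_1}\le N^\kappa$. Since $\nu\le t$, the permutation $\sigma_j$ preserves the form~\eqref{eq:simple} at this scale.

A \emph{state} assigns to every live $j\ne1$ a set $I_j$ of integers in $(\theta\nu,\nu]$. It stands for the sum in which the bits $(1,i)$ and $(j,i)$ are swapped in the argument of $G_j$, for all $i\in I_j$. We start with empty sets. A state is \emph{final} if every $I_j$ omits at most $\theta\nu$ integers of $(\theta\nu,\nu]$. For $\ell=0$ the initial state is final, so the first case below includes the base of the induction.

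\emph{Final states.} Let $S$ consist of the bits $(l,i)$ with $l\ge2$ and $i\le\nu$, where we require $i\in I_l$ if $l$ is live. Then $|S|\ge(k-1)(1-2\theta)\nu-O(1)$. After the swaps, the table $f$ of every live simple function is independent of $a_S$. A function $G_j$ that is not live also has the form required by Lemma~\ref{lem:aligned}, with $W_j=G_j$ and a single term. All directions are disjoint from each other and from $S$. Applying the lemma to each of the $O(N^{k\eta})$ products takes time
\[
O\bigl(r^kN^{2k\eta}\,2^{-\nu(1/200-2k\theta)}\bigr)=O(r^kN^{-\eps_0}),\qquad \eps_0=\frac{\kappa}{1000D_1},
\]
for small $\eta$. This also covers the time to compute~\eqref{eq:simple}.

\emph{Other states.} Choose $j$ such that the set $I$ of integers omitted by $I_j$ has more than $\theta\nu$ elements. Apply~\eqref{eq:symm} to the current function $G_j$, using the pairs $\{(1,i),(j,i)\}$ with $i\in I$. Every $\gamma\ne\id$ leads to a state in which $I_j$ has grown by at least $\theta\nu/4$. So a final state is reached after at most $4k/\theta$ steps.

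Suppose that states with at most $h-1$ remaining steps take time $O(r^kN^{-\eps_{h-1}})$. For a state with at most $h$ remaining steps, choose
\[
K=\Theta(N^\rho),\qquad\rho=\min\{\eps_{h-1}/2,\ \theta\kappa/(20D_1)\}.
\]
Then $K\le2^{|I|/8}$, as Lemma~\ref{lem:swap} requires. The terms with $\gamma\ne\id$ take total time $O(r^kN^{-\eps_{h-1}/2})$.

For the remaining term, we compute the compressed table of $\widehat G_j$, one simple summand at a time. Fix all bits $(l,i)$ with $i>\nu$. On the resulting block, the $O(2^{k\nu}/K)$ values of the symmetrized summand are a linear image of $2^\nu T$ values of $f$. The matrix of this map is determined by $W$. Since $W$ is $N^C$-compressed, the blocks can be arranged, with constant-factor padding, in groups of $N^C$ that share their matrix. For large $C$, building the matrices is negligible, and Fact~\ref{fact:mm}(b) gives total time
\[
O\bigl(r^kN^{2\eta}\,(T\,2^{-(k-1)\nu}+1/K)\bigr)=O(r^kN^{-\rho/2}).
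\]

The function $\widehat G_j$ is $K/2$-compressed in direction $\{1,j\}\times I$. This direction contains no bit that was used before. Replacing $G_j$ by $\widehat G_j$ and $t$ by $\lfloor\theta\nu\rfloor$ therefore gives a configuration of order $\ell-1$ and width $\rho/2$. By induction, we may take
\[
\eps_h=\min\{\eps_{h-1}/2,\ \rho/2,\ \eps(\ell-1,\rho/2)\}.
\]
Finally, let $\eps(\ell,\kappa)=\eps_{4k/\theta}$. Only finitely many constants $\eps_h$ and $\rho$ occur, and none of them depends on $\eta$, $C$ or $D$. So these three can be chosen last, in the stated order.
\end{proof}

\section{Conclusion and Outlook}

The exponent $d/2$ is not optimal for Klee's measure problem in any dimension $d\ge3$, and the leading constant $1/2$ is not optimal as $d\to\infty$. Hence no true hypothesis can close the gaps left in~\cite{GK23} by raising the lower bounds to $d/2$.

We do not determine the true exponent, and our saving is far too small to be practical. It would be interesting to obtain a substantial saving for $d=3$, or to decide whether $n^{d/3+o(d)}$ can be reached. The depth problem remains open on the word RAM. Identity~\eqref{eq:symm} relies on cancellation, which is why we can maximize only by means of long numbers.

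\begin{thebibliography}{99}
\bibitem{ALPPW26} J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams. Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.
\bibitem{AV26} J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.
\bibitem{Bringmann12} K.~Bringmann. An improved algorithm for Klee's measure problem on fat boxes. \emph{Comput. Geom.}, 45, 2012.
\bibitem{Chan10} T.~M. Chan. A (slightly) faster algorithm for Klee's measure problem. \emph{Comput. Geom.}, 43, 2010.
\bibitem{Chan13} T.~M. Chan. Klee's measure problem made easy. In \emph{FOCS}, 2013.
\bibitem{CIMY26} T.~M. Chan, R.~Itakura, Z.~Ma, and Y.~Yu. The 3-uniform hyperclique hypothesis is false. arXiv:2611.06813, 2026.
\bibitem{Coppersmith82} D.~Coppersmith. Rapid multiplication of rectangular matrices. \emph{SIAM J. Comput.}, 11, 1982.
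\bibitem{Emmerich26} M.~T.~M. Emmerich. On the arithmetic complexity of hypervolume indicator computation and Klee's measure problem: Lower bounds via reduction from the permanent. arXiv:2612.01636, 2026.
\bibitem{Fischer26} N.~Fischer. The hyperclique hypothesis is false. arXiv:2611.03880, 2026.
\bibitem{GK23} E.~Gorbachev and M.~K\"unnemann. Combinatorial designs meet hypercliques: Higher lower bounds for Klee's measure problem and related problems in dimensions $d\ge4$. In \emph{SoCG}, 2023. arXiv:2303.08612.
\bibitem{Klee77} V.~Klee. Can the measure of $\bigcup_1^n[a_i,b_i]$ be computed in less than $O(n\log n)$ steps? \emph{Amer. Math. Monthly}, 84, 1977.
\bibitem{Kunnemann22} M.~K\"unnemann. A tight (non-combinatorial) conditional lower bound for Klee's measure problem in 3D. In \emph{FOCS}, 2022.
\bibitem{LottiRomani83} G.~Lotti and F.~Romani. On the asymptotic complexity of rectangular matrix multiplication. \emph{Theoret. Comput. Sci.}, 23, 1983.
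\bibitem{NW94} N.~Nisan and A.~Wigderson. Hardness vs randomness. \emph{J. Comput. Syst. Sci.}, 49, 1994.
\bibitem{OY91} M.~H. Overmars and C.-K. Yap. New upper bounds in Klee's measure problem. \emph{SIAM J. Comput.}, 20, 1991.
\bibitem{Pan78} V.~Ya. Pan. Strassen's algorithm is not optimal. In \emph{FOCS}, 1978.
\bibitem{Rect26} Rectangular $k$-wise matrix multiplication, triangle listing, and unified fine-grained refutations. Preprint, arXiv:2612.27091, 2026.
\bibitem{Yuval76} G.~Yuval. An algorithm for finding all shortest paths using $N^{2.81}$ infinite-precision multiplications. \emph{Inf. Process. Lett.}, 4, 1976.
\end{thebibliography}

\appendix

\section{Reductions}\label{app:reductions}

This appendix obtains a polynomial saving in each dimension $d\ge3$. Appendix~\ref{app:large} makes the saving linear in $d$.

Sort the coordinates and break ties by inserting intervals of length zero. An instance then lives on a grid $\{0,\dots,m-1\}^d$, where $m=O(n)$ is a power of four. Each position $x$ on axis $i$ has a real \emph{mass} $\mu_i(x)$. Boxes are products of integer intervals $[s,t)$, and their endpoints on each axis are distinct. The \emph{value} of a set of grid points is the sum of $\prod_i\mu_i(x_i)\prod_{B\ni x}z_B$ over its points. We want the value of the whole grid.

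An endpoint is \emph{inside} $[s,t)$ if it lies strictly between $s$ and $t$. An instance is \emph{pairwise} if every box restricts only two coordinates $i,j$. Such a box is a \emph{rectangle} $R=R_i\times R_j$ of \emph{type} $ij$, and its endpoints on the other axes are ignored. A corner is inside a region if both of its coordinates are.

We use two standard data structures with polylogarithmic time per operation. A segment tree maintains weighted intervals $I$ under insertions and deletions, and reports $\sum_{x\in J}\mu_i(x)\prod_{I\ni x}z_I$ for a query interval $J$. (Zero weights are counted separately.) A range tree reports the product of the weights of all rectangles whose endpoints lie in given ranges.

\subsection{Partitions}\label{app:partition}

Let $\mathcal T$ be a family of pairs and triples of axes that contains all pairs within its triples. For $s=1,2,4,\ldots\le\sqrt m$, we define nested partitions $\mathcal P_s$ of the grid into \emph{regions}, following~\cite{OY91}. Having chosen intervals $\Delta_1,\dots,\Delta_{l-1}$, we cut axis $l$
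\begin{enumerate}
\item at the multiples of $m/s$,
\item at the cuts made in $\mathcal P_{s/2}$ for the intervals that contain $\Delta_1,\dots,\Delta_{l-1}$, and
\item for each $I\in\mathcal T$ with $\max I=l$, at the $s$-quantiles of the endpoints on axis $l$ of those boxes that have an endpoint inside $\Delta_i$ for every $i\in I\setminus\{l\}$.
\end{enumerate}
These are $O(s)$ cuts, so there are $O(s^d)$ regions. Each step inspects $O(m/s)$ boxes, so the construction takes time $\tO(s^{d-2}m)$. By induction on $|I|$, for every region and every $I\in\mathcal T$, at most $2^{|I|}m/s^{|I|}$ boxes have endpoints inside the region's intervals on all axes of $I$.

The \emph{list} of a region consists of the boxes that meet it and have endpoints inside its intervals on at least two axes. Every other box that meets the region only rescales the masses on one interval of one axis. We traverse the hierarchy depth-first and keep these rescalings in $d$ segment trees. Entering a region takes time $\tO(1+L)$, where $L$ is the length of its parent's list. At any region, we can then write down an equivalent instance of size linear in its own list, as in~\cite{Chan13}.

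\begin{lemma}\label{lem:pairwise}
An instance with $n$ boxes reduces in time $\tO(n^{(d+1)/3})$ to $O(n^{d/3})$ pairwise instances of size $O(n^{1/3})$.
\end{lemma}
\begin{proof}
Let $\mathcal T$ contain all pairs and triples, and stop at $s=\Theta(m^{1/3})$ with $s^3>8m$. The lists have length $O(m/s^2)$, and no box restricts three coordinates within a region. The traversal takes time $\tO(s^{d-2}m)$.
\end{proof}

\subsection{Regular cells}

From now on the instance is pairwise and $m=r^2$. Cut each axis into $r$ \emph{slabs} of length $r$. A product of $d$ slabs is a \emph{cell} $a=(a_1,\dots,a_d)$, and its projections $(a_i,a_j)$ are \emph{squares}. For a power of two $q$, a \emph{$q$-band} is an aligned union of $q$ consecutive slabs. A \emph{$q$-strip} is the product of a slab on one axis and a $q$-band on another.

The \emph{load} of a square of type $ij$ is the least power of two $\ell\ge1$ such that, for every $q$, both $q$-strips containing the square have at most $q\ell$ corners of type $ij$ inside. A $q$-band contains the coordinates of at most $2qr$ corners. Counting separately for each $q$ and each orientation gives:
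\begin{equation}\label{eq:rare}
\text{for each slab $a_i$ and axis $j$, only $\tO(r/\ell)$ squares $(a_i,a_j)$ have load at least $\ell$.}
\end{equation}
A \emph{pattern} prescribes a load $\ell_{ij}$ for every pair of axes. There are polylogarithmically many patterns. So it suffices to compute, for one pattern, the value of the set $Y$ of cells whose squares have the prescribed loads.

Let $N$ be a power of two with $N^5\le r$. Divide each slab into $N^5$ equal \emph{fine intervals}. A \emph{supercell} is a product $E_1\times\dots\times E_d$ of $N$-bands. For distinct $i,j,l$, it has a \emph{collision} at $(i,j,l)$ if one fine interval contains the $i$-coordinates of both a corner of type $ij$ in $E_i\times E_j$ and a corner of type $il$ in $E_i\times E_l$. Each of the $rN^5$ fine intervals on an axis contains the coordinates of at most $2r/N^5$ corners. Hence
\begin{equation}\label{eq:collisions}
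\text{at most a fraction $4/N^2$ of the triples $(E_i,E_j,E_l)$ collide.}
\end{equation}
The colliding triples can be listed in time $O(r^3/N^5)$.

\begin{proposition}\label{prop:regular}
For every $k\ge3$ there are $\delta,\eta\in(0,1/10]$ such that the following holds for every multiple $d$ of $k$. Let $N$ be the largest power of two that is at most $r^\delta$. Suppose that all prescribed loads are at most $H\le N^\eta$, and let $\Xi$ be a given set of supercells without collisions. Then the value of the cells of $Y$ that lie in $\Xi$ can be computed in time $O(r^dN^{-\eta d})$.
\end{proposition}
\begin{proof}
\emph{Product form.} The axis-parallel lines through the corners inside a square cut it into \emph{tiles}. A tile $\tau=\tau_i\times\tau_j$ has no corner inside. So every rectangle of type $ij$ that meets it satisfies $R_i\supseteq\tau_i$ or $R_j\supseteq\tau_j$. Define
\[
\phi_{ij}(x)=[x\in\tau_i]\prod_{R:\ R_j\supseteq\tau_j,\ x\in R_i}z_R ,
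\]
where $R$ ranges over this type, and define $\phi_{ji}$ symmetrically. In $\phi_{ij}(x_i)\phi_{ji}(x_j)$, exactly the rectangles that contain $\tau$ are counted twice. Divide the function with the smaller first index by the product of their weights, unless this product is zero. Now $\phi_{ij}(x_i)\phi_{ji}(x_j)$ is the product of the weights of the rectangles containing $(x_i,x_j)$ if this point lies in $\tau$, and it is zero otherwise.

The \emph{breakpoints} of a cell $a$ on axis $i$ are the left end of the slab $a_i$ and the $i$-coordinates of the corners inside the squares $(a_i,a_j)$. We give the left end the \emph{name} $0$, and the $h$-th distinct coordinate from $(a_i,a_j)$ the name $(j,h)$. For cells of $Y$ we have $h\le H$.

Fix one of the $O(H^d)$ tuples $\lambda=(\lambda_1,\dots,\lambda_d)$ of names with $h\le H$. Let $b_i$ be the breakpoint named $\lambda_i$, and let $\phi_{ij}$ refer to the tile containing $(b_i,b_j)$. Put
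\[
F_i(a)=\sum_x\mu_i(x)\prod_{j\ne i}\phi_{ij}(x).
\]
We set $F_i(a)=0$ instead if some name in $\lambda$ does not occur in $a$, or if some square $(a_i,a_j)$ has the wrong load. On axis $i$, the chosen tiles intersect in the interval from $b_i$ to the next breakpoint or the end of the slab. As $\lambda$ varies, the products of these intervals partition the cell. Hence $\sum_\lambda\prod_iF_i(a)$ is the value of $a$ if $a\in Y$, and zero otherwise.

\emph{Short descriptions.} Fix $\lambda$, an axis $i$ and a power of two $q\le N$. For $j\ne i$, let $A_j$ be the $q$-band containing $a_j$. Write $\phi_{ij}=\psi_{ij}\chi_{ij}$, where $\psi_{ij}$ collects the factors $z_R$ with $R_j\supseteq A_j$, and $\chi_{ij}$ collects everything else. The function $\psi_{ij}$ depends on $a$ only through $A_j$. Every rectangle that contributes a nonconstant factor to $\chi_{ij}$ has an endpoint inside $A_j$. So within the slab $a_i$, the function $\chi_{ij}$ jumps only at $i$-coordinates of corners inside the strip $a_i\times A_j$.

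If one of these strips has more than $qH$ corners inside, then $F_i(a)=0$, and we set $f_i=0$ below. Otherwise the corners of the $d-1$ strips cut the slab into $O(qH)$ intervals $I_y$. We name each interval by its left end $x_y$, so $y$ is $0$ or a pair $(j,h)$ with $h\le qH$. Then
\begin{equation}\label{eq:description}
F_i(a)=\sum_yf_i(a,y)\,W_i(a,y),\qquad f_i(a,y)=\sum_{x\in I_y}\mu_i(x)\prod_{j\ne i}\psi_{ij}(x).
\end{equation}
Here $W_i(a,y)$ is $\prod_{j\ne i}\chi_{ij}(x_y)$, times the indicator of the name and load conditions above. For names $y$ that do not occur, we put $f_i=0$. Note that $f_i$ depends only on $a_i$, $y$ and the bands $A_j$.

To compute $f_i$, fix $a_i$ and all bands but one, and sweep the last band. Rectangles whose $i$-projection contains the slab contribute a common factor, found by range queries. At most $r$ other rectangles meet the slab, and each enters and leaves a segment tree at most once. Each of the $r/q$ positions needs $O(qH)$ queries. The whole table takes time $\tO(r^dH/q^{d-2})$.

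\emph{The weights.} Suppose that $a$ lies in a supercell without collisions. Given $a_i$ and $a_j$, the number $\chi_{ij}(x_y)$ is determined by the positions of $b_i$, $b_j$ and $x_y$ relative to the corners of type $ij$ in the supercell. If one of these three points is the left end of a slab or comes from a corner of type $ij$, then it is determined by its name and $(a_i,a_j)$. Otherwise it comes from a corner of another type. Its fine interval then contains no coordinate of a corner of type $ij$ in the supercell. So we may replace the point by the left end of its fine interval.

We therefore sum over guesses for the fine intervals of $b_1,\dots,b_d$ and $x_y$ within their slabs. There are $N^5$ options for each point. Checking a guess, or checking that a name occurs, involves only two coordinates of $a$. Given the guesses, so does each factor $\chi_{ij}(x_y)$ and each load condition. After $\tO(m)$ preprocessing, all these factors can be evaluated in polylogarithmic time, using range trees and the sorted corners of the strips.

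\emph{Applying Theorem~\ref{thm:thin}.} Split the axes into $k$ groups of $g=d/k$ axes. Interleave the bits of the slab indices in each group to form a single index below $r^g$. To each group assign the product of its functions $F_i$, multiplied by the indicator of $\Xi$. We claim that these $k$ functions are thin, with $r^g$ and $N^g$ in place of $r$ and $N$.

For scale $\nu$, take $q=2^{\lceil\nu/g\rceil}$ and multiply the representations~\eqref{eq:description} in the group. Absorb the indicator of $\Xi$ into the product of the tables $f_i$. This gives $O((qH)^g)=O(2^\nu H^g)$ terms. The product table does not depend on the low $\nu$ bits of the other groups. Since $d\ge3g$, it can be computed in time $\tO(r^dH^g/q^g)$.

The guesses for $b_1,\dots,b_d$ can be shared within the group, so there are $N^{5(d+g)}=(N^g)^{5(k+1)}$ guesses in total. Every factor involves at most two groups, so it is independent of one of the first three. Collecting the factors accordingly gives $u_1,u_2,u_3$.

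Let $\eta_0\le1/2$ and $D$ be constants from Theorem~\ref{thm:thin} for $\alpha=5(k+1)$. Put $\eta=\eta_0/(3k)$ and $\delta=1/\max\{D,10\}$. Then the functions are $(\alpha,\eta_0)$-thin. Summing over $\lambda$ takes time $\tO(H^dr^dN^{-g\eta_0})=O(r^dN^{-\eta d})$.
\end{proof}

\subsection{Irregular cells}

\begin{lemma}\label{lem:heavy}
If some prescribed load exceeds $H$, where $1\le H\le r$, then the value of $Y$ can be computed in time $\tO(r^dH^{-1/(d+3)})$.
\end{lemma}
\begin{proof}
Say $\ell_{12}>H$. Let $t=\Theta(H^{1/(d+3)})$ be a power of two, and put $s=r/t$. Use the partitions of Appendix~\ref{app:partition}, where $\mathcal T$ contains all pairs except $\{1,2\}$. Axes $1$ and $2$ are then cut uniformly. So each region of $\mathcal P_s$ projects onto one of $s^2$ planar regions $Q$, and there are $O(s^{d-2})$ regions above each $Q$.

Let $n_Q$ be the number of corners of type $12$ inside $Q$. A region above $Q$ lists at most $n_Q$ rectangles of type $12$, and $O(m/s^2)=O(t^2)$ other rectangles. Since $\sum_Qn_Q=O(m)$, and likewise on the coarser levels, the traversal takes time $\tO(s^{d-2}m)$.

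By~\eqref{eq:rare}, only $\tO(m/H)$ choices of $Q$ contain a square of load $\ell_{12}$. Consider a region above such a $Q$. It meets $O(t^2)$ squares. Add those with the wrong load as rectangles of weight $0$. Cut every axis at the endpoints of the added rectangles and of the listed rectangles of types other than $12$. This gives a grid with $O(t^2)$ intervals per axis.

For each of the $O(t^4)$ grid boxes in the plane of axes $1$ and $2$, compute its two-dimensional value with respect to the listed rectangles of type $12$. To do so, traverse a quadtree on this grid as in Appendix~\ref{app:partition}, and run a plane sweep at each leaf. Every corner is inside at most one node per level, so this takes time $\tO(n_Q+t^4)$. The weights of all other rectangles are constant on grid boxes. So we finish the region by summing over its $O(t^{2d})$ grid boxes.

The total time is $\tO(s^{d-2}m+(m/H)s^{d-2}t^{2d})=\tO(r^d(t^{2-d}+t^{d+2}/H))=\tO(r^d/t)$.
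\end{proof}

\begin{proposition}\label{prop:fixed}
For every $d\ge3$ there is $\eps_d>0$ such that pairwise instances can be solved in time $O(r^{d-\eps_d})$.
\end{proposition}
\begin{proof}
Take $N$ and $\eta$ from Proposition~\ref{prop:regular} with $k=d$, and let $H=N^{\min\{\eta,1/(2d+2)\}}$. Lemma~\ref{lem:heavy} handles all patterns with a load above $H$. For the other patterns, Proposition~\ref{prop:regular} handles the supercells without collisions.

By~\eqref{eq:collisions}, $O(r^d/N^2)$ cells remain. For these we evaluate~\eqref{eq:description} directly with $q=N$, using the exact points $b_i$ and $x_y$. For each $\lambda$, this takes time $\tO(NH)$ per cell, after $\tO(r^dH/N)$ time for the tables. The total is $\tO(r^dH^{d+1}/N)=\tO(r^dN^{-1/2})$.
\end{proof}

\section{Large Dimensions}\label{app:large}

For large $d$, we can afford $\tO(m)$ time per cell, and we can enumerate a small fraction of the axes completely. We first treat patterns with many large loads.

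\begin{lemma}\label{lem:forest}
Let $\Lambda$ be the largest product of the prescribed loads along a spanning tree on the $d$ axes. The value of $Y$ can be computed in time $\tO(r^{d+2}\Lambda^{-1/4})$.
\end{lemma}
\begin{proof}
Applying~\eqref{eq:rare} along the tree, we can list the cells of $Y$ in time $\tO(r^d/\Lambda)$.

Break ties between loads by a fixed order. Let $\mathcal M$ be the matching of those pairs that have the largest load at both of their axes. Let $\ell'_i$ be the largest load of a pair outside $\mathcal M$ that contains $i$. Then $\ell_{ij}\le(\ell'_i\ell'_j)^{1/2}$ for all $ij\notin\mathcal M$.

Subdivide a cell of $Y$ axis by axis. On axis $l$, make the following $O(\sqrt{\ell'_l})$ cuts in each current piece, considering only pairs outside $\mathcal M$. For $j>l$, cut at quantiles so that at most $\ell_{lj}/\sqrt{\ell'_l}\le\sqrt{\ell'_j}$ corners of type $lj$ remain inside each new piece. For $i<l$, cut at all remaining corners of type $il$. We obtain $O(\prod_i\sqrt{\ell'_i})$ pieces, in which only pairs of $\mathcal M$ have corners inside. The value of such a piece is a product of one- and two-dimensional values, which we compute in time $\tO(m)$.

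It remains to show that $\prod_i\ell'_i\le\Lambda^{3/2}$. For $x\ge1$, consider the graph of pairs with load greater than $x$. If $\ell'_i>x$, then $i$ lies in a component with at least three vertices, because a component with two vertices is a pair of $\mathcal M$. A component with $v\ge3$ vertices contains $v-1\ge2v/3$ edges of the maximum spanning tree. So the number of $i$ with $\ell'_i>x$ is at most $3/2$ times the number of tree edges with load greater than $x$. Integrating over $\log x$ proves the inequality.
\end{proof}

\begin{proposition}\label{prop:large}
There is an absolute constant $\eps'>0$ such that, for all sufficiently large $d$, pairwise instances can be solved in time $O(r^{(1-\eps')d})$.
\end{proposition}
\begin{proof}
Take $\delta$, $\eta$ and $N$ from Proposition~\ref{prop:regular} with $k=3$. Put
\[
\eps=\delta\eta,\qquad\theta=\eps/16,\qquad\theta_0=\theta\delta/2,\qquad H=N^{\min\{\eta,\theta/2\}}.
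\]
None of these depends on $d$. Fix a pattern, and let $Z_0$ be the set of axes that belong to a pair of load greater than $H$. If $|Z_0|\ge\theta_0d$, then $\Lambda\ge H^{\theta_0d/2}$, and Lemma~\ref{lem:forest} takes time $\tO(r^{d+2}H^{-\theta_0d/8})$. So assume $|Z_0|<\theta_0d$.

For each supercell on the axes outside $Z_0$, greedily choose a maximal family of collisions whose triples of axes are pairwise disjoint. This takes time $\tO((r/N)^d)$ in total. Let $Z_1$ be the union of the triples. We distinguish two cases.
\begin{enumerate}
\item The family has at least $\theta d$ members. Disjoint triples involve independent choices of bands. So by~\eqref{eq:collisions}, this holds for a fraction $O(N^{-2\theta d})$ of the supercells. For these, enumerate the $r^{2|Z_0|}$ grid points on the axes in $Z_0$, the cells on the other axes, and the $O(H^d)$ tuples of names. Evaluate each product $\prod_iF_i(a)$ from its definition in time $\tO(m)$. The total time is
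\[
\tO\bigl(r^{d+|Z_0|+2}N^{-2\theta d}H^d\bigr)=\tO\bigl(r^{d+2}N^{-\theta d}\bigr).
\]

\item The family has fewer than $\theta d$ members. We treat each of the constantly many possible sets $Z_1$ separately. Choose $Z\supseteq Z_0\cup Z_1$ such that $|Z|\le4\theta d+2$ and $3$ divides $d-|Z|$. Enumerate the $r^{2|Z|}$ grid points on the axes in $Z$. For a fixed point, the rectangles and load conditions that involve $Z$ only rescale the masses on the other axes.

Let $\Xi$ consist of the supercells on the other axes that, together with this point, fall into the present case with the set $Z_1$. By maximality of the family, they have no collisions. All remaining loads are at most $H$. So Proposition~\ref{prop:regular} applies with $k=3$, and the total time is
\[
O\bigl(r^{2|Z|+(1-\eps)(d-|Z|)}\bigr)=O\bigl(r^{(1-\eps/2)d+4}\bigr).
\]
\end{enumerate}
Every bound above has the form $\tO(r^{(1-\Omega(1))d+4})$ with an absolute implied constant in the exponent. The proposition follows.
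\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Use Proposition~\ref{prop:large} for large $d$, and Proposition~\ref{prop:fixed} for the finitely many other dimensions. This gives an absolute constant $\eps>0$ such that pairwise instances of size $m$ take time $O(m^{(1-\eps)d/2})$ for all $d\ge3$. By Lemma~\ref{lem:pairwise}, a general instance takes time
\[
\tO\bigl(n^{(d+1)/3}\bigr)+O\bigl(n^{d/3}\cdot n^{(1-\eps)d/6}\bigr)=\tO\bigl(n^{4d/9}\bigr)+O\bigl(n^{(1/2-\eps/6)d}\bigr).
\]
So any $c$ with $\max\{4/9,\ 1/2-\eps/6\}<c<1/2$ works.
\end{proof}

\end{document}
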